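\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\Vol{{\rm Vol}\,}
\def\len{{\rm length}\,}

\begin{document}
\title[Optimal pinching constants]{Optimal pinching constants for hypersurfaces with large $\lambda_1$ or small extrinsic radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed surface of genus $g\geqslant1$ embedded in $\R^3$ satisfies the Reilly inequality on $\lambda_1$ with a relative gap of at least $c\,ge^{-g/2}$, and that this order of magnitude is optimal. This gives a sphere theorem with no assumption on the curvature or the area. For immersed surfaces of large genus there is no gap. We also prove that a complete hypersurface of $\R^{n+1}$ with principal curvatures in $[-1,1]$ and extrinsic radius less than $3$ is diffeomorphic to the standard sphere. The constant $3$ is optimal in every dimension $n\geqslant2$.
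\end{abstract}

\maketitle

\section{Introduction}

When the round sphere is the only extremal manifold for a geometric inequality, one wants to know how close to equality a manifold of another topological type can come. We study this question for two classical inequalities on Euclidean hypersurfaces.

Let $X:M^n\to\R^{n+1}$ be a smooth immersion of a closed, connected manifold, $n\geqslant2$. We write $B$ for its shape operator, $|B|$ for the largest absolute value of a principal curvature, $H$ for the average of the principal curvatures, and $\|\cdot\|_p$ for the $L^p$ norm of the normalized volume. The first nonzero eigenvalue of the Laplacian satisfies the inequality of Reilly \cite{Re},
\begin{equation}\label{reilly}
\lambda_1\leqslant n\|H\|_2^2 .
\end{equation}
The radius $R_{ext}$ of the smallest ball containing $X(M)$ satisfies the inequality of Hasanis and Koutroufiotis \cite{HK},
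\begin{equation}\label{hk}
1\leqslant R_{ext}\|H\|_2\leqslant R_{ext}\|B\|_\infty .
\end{equation}
In both cases the extremal hypersurfaces are the round spheres. For \eqref{reilly} we consider the pinching
$$(\Lambda_\varepsilon)\qquad\qquad n\|H\|_2^2\leqslant(1+\varepsilon)\lambda_1 .$$

Colbois and Grosjean \cite{CG} and Roth \cite{Ro} proved that almost extremal hypersurfaces are diffeomorphic to a sphere, with a pinching constant that depends on $\|B\|_\infty$. Aubry, Grosjean and Roth \cite{AGR} reduced the auxiliary hypothesis to a bound on $\Vol M\,\|B\|_q^n$ for some $q>n$ (see \cite{HX} for other ambient spaces). These theorems use norms of $H$ stronger than $\|H\|_2$, and their constants are far from optimal.

Without an auxiliary hypothesis, the known results are negative. Concentric spheres joined by small catenoids almost realize $R_{ext}\|H\|_2=1$, and for $n=2$ they can have any genus \cite{AGR}. Their $\lambda_1$ tends to $0$. For $n\geqslant3$, Aubry and Grosjean \cite{AG1,AG2} showed that every closed manifold that immerses in $\R^{n+1}$ has immersions satisfying $(\Lambda_\varepsilon)$ with $\varepsilon$ arbitrarily small. They attach a tiny copy of the manifold to a sphere. This fails for $n=2$, where $\int_MH^2$ is scale invariant.

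There remains the Reilly inequality for surfaces. Our main result shows that it does control the topology of embedded surfaces, and gives the best pinching constant up to a universal factor. We set
$$\varepsilon_g=\inf\Bigl\{\frac{2\|H\|_2^2}{\lambda_1}-1\ :\ M\subset\R^3\text{ closed, connected, embedded, of genus }g\Bigr\}.$$

\begin{theorem}\label{main}
There are universal constants $0<c<C$ such that, for every $g\geqslant1$,
\begin{align}
\varepsilon_g&\geqslant c\,(g+1)e^{-g/2},\label{lower}\\
\varepsilon_g&\leqslant C\,(g+1)e^{-g/2}.\label{upper}
\end{align}
\end{theorem}

So an embedded surface that satisfies $(\Lambda_\varepsilon)$, with $\varepsilon$ small, is a sphere or has genus at least
$$2\log\frac1\varepsilon+2\log\log\frac1\varepsilon-C,$$
and this bound is attained up to the additive constant. Below the threshold, the metric and the whole spectrum are close to those of the round sphere.

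\begin{corollary}\label{cor}
There are universal constants $c,C>0$ with the following property. Let $g\geqslant1$ and let $M\subset\R^3$ be a closed, connected, embedded surface of genus at most $g$ that satisfies $(\Lambda_\varepsilon)$ with $\varepsilon<c\,(g+1)e^{-g/2}$. Then there is a $(1+C\sqrt\varepsilon)$-bi-Lipschitz diffeomorphism from $M$ onto the round sphere of radius $1/\|H\|_2$. In particular,
$$\bigl|\lambda_k(M)-\|H\|_2^2\,\lambda_k(\S^2)\bigr|\leqslant C\sqrt\varepsilon\,\|H\|_2^2\,\lambda_k(\S^2)\qquad\text{for all }k.$$
\end{corollary}

\begin{remark}
The surfaces that prove \eqref{upper} consist of two spherical sheets joined by $g+1$ necks. As $g\to\infty$ they satisfy $\lambda_1\to2$, $\|H\|_\infty\to1$ and $\Vol M\to8\pi$. Only $|H|$ is almost constant on them. This is why stability results for Alexandrov's theorem, such as \cite{JN}, do not apply to our problem.
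\end{remark}

Embeddedness cannot be dropped.

\begin{theorem}\label{immersed}
There is an integer $g_0$ such that, for every $g\geqslant g_0$ and every $\varepsilon>0$, the closed orientable surface of genus $g$ has an immersion in $\R^3$ that satisfies $(\Lambda_\varepsilon)$.
\end{theorem}

For the extrinsic radius, the examples of \cite{AGR} show that a sphere theorem must involve more than $\|H\|_2$. We find the best constant for the right-hand side of \eqref{hk}. Compactness is part of the conclusion.

\begin{theorem}\label{radius}
Let $X:M^n\to\R^{n+1}$, $n\geqslant2$, be a complete, connected, bounded, immersed hypersurface. If
$$R_{ext}\,\sup_M|B|<3,$$
then $M$ is diffeomorphic to the standard sphere $\S^n$.
\end{theorem}

\begin{remark}
For $1\leqslant j\leqslant n-1$, the tube of radius $1$ about a round $j$-sphere of radius $2$ is diffeomorphic to $\S^j\times\S^{n-j}$. Its extrinsic radius is $3$ and its principal curvatures are $1$ and $\frac{\cos\theta}{2+\cos\theta}\in[-1,\frac13]$. So the constant is optimal. Such tubes appear in Gromov's study of immersions of least curvature in a ball \cite{Gr}. As far as we know, the conclusion of Theorem \ref{radius} was available only for values up to $2$ or slightly beyond; below $2$ the hypersurface is star-shaped (see \cite{Gr,Pe1}). In arbitrary codimension the threshold is $2/\sqrt3$, by a theorem of Petrunin \cite{Pe2}.
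\end{remark}

We do not determine whether $\varepsilon_g\,e^{g/2}/g$ converges, the least value of $g_0$, or the hypersurfaces with $R_{ext}\sup|B|=3$.

The exponential in Theorem \ref{main} comes from the logarithmic capacity of small discs, as in the crushed ice problem of Rauch and Taylor \cite{RT}. Removing $N$ evenly spread discs of radius $N^{-1/2}e^{-\ell}$ from $\S^2$ gives a first Dirichlet eigenvalue close to $N/2\ell$, which equals $2$ when $\ell=N/4$. Exponentially small necks of the same origin occur in Kapouleas' doublings of the equator of $\S^3$ \cite{Ka} and in the equivariant eigenvalue problems of Karpukhin, Kusner, McGrath and Stern \cite{KKMS}. Our examples combine this mechanism with the necks of \cite{AGR}. Most of the work lies in \eqref{lower}, where the sheets and the necks have to be found on an arbitrary surface, from $L^2$ information only, and their sizes estimated on average up to a bounded factor.

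Section \ref{prel} collects the known results that we use, and Theorem \ref{radius} is proved in Section \ref{secradius}. In Section \ref{secest} we estimate the part of an almost extremal surface that is far from tangent to the sphere. We cut the surface into sheets in Section \ref{secsheets}, and prove Inequality \eqref{lower} and Corollary \ref{cor} in Section \ref{seclower}. The examples that give Inequality \eqref{upper} and Theorem \ref{immersed} are in Section \ref{secex}.

From now on, $C$ denotes a positive universal constant, not necessarily the same at each occurrence. Integrals are not normalized. We write $B(x,s)$ for Euclidean balls and $D(y,s)$ for geodesic discs of $\S^2$.

\section{Preliminaries}\label{prel}

\subsection{The position vector}
Let $\nu$ be a unit normal, $B=d\nu$, $p=\langle X,\nu\rangle$ and $Z=X-p\nu$. With the nonnegative Laplacian $\Delta$, we have
\begin{equation}\label{basic}
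\nabla\frac{|X|^2}2=Z,\qquad\nabla p=BZ,\qquad\nabla Z={\rm Id}-pB,\qquad\Delta\frac{|X|^2}2=n(Hp-1).
\end{equation}
In particular $\int_MHp=\Vol M$ when $M$ is closed.

\subsection{Inequalities for surfaces}
Let $M\subset\R^3$ be a closed, connected, embedded surface of genus $g$, and $W=\int_MH^2$. Then $W\geqslant4\pi$, and $W\geqslant2\pi^2$ if $g\geqslant1$ by the theorem of Marques and Neves \cite{MN}. The Gauss--Bonnet formula and the theorems of Hersch \cite{He} and Yang and Yau \cite{YY} give
\begin{equation}\label{yy}
\int_M|B|^2\leqslant4W+8\pi(g-1),\qquad\lambda_1\Vol M\leqslant8\pi(g+1).
\end{equation}
By Simon's monotonicity formula \cite[Section 1]{Si}, for all $s>0$,
\begin{align}
&\Vol(M\cap B(x,s))\leqslant CWs^2&&\text{for }x\in\R^3,\label{s1}\\
&1\leqslant C\int_{M\cap B(x,s)}(s^{-2}+H^2)&&\text{for }x\in M.\label{s2}
\end{align}
The Michael--Simon inequality \cite{MS} reads
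\begin{equation}\label{ms}
\int_Mf^2\leqslant C\Bigl(\int_M|\nabla f|+|Hf|\Bigr)^2 .
\end{equation}
It implies $\Vol U\leqslant C(\len\partial U)^2$ for every smooth domain $U\subset M$ such that $\int_UH^2$ is below a universal constant.

\subsection{Partitions of the sphere}\label{part}
There are $c_0,C_0>0$ such that, for large $N$ and $\rho=c_0N^{-1/2}$, the sphere $\S^2$ has a partition into $N$ sets $V_j$ of area $4\pi/N$ with
$$D(y_j,4\rho)\subset V_j\subset D(y_j,C_0\rho)$$
for some points $y_j$ (see \cite{GL}). The discs $D(y_j,C_0\rho)$ then have bounded overlap.

\section{Proof of Theorem \ref{radius}}\label{secradius}

After a translation and a dilation, we have $|B|\leqslant k<1$ and $|X|\leqslant R<3$. Let $\tilde M$ be a connected component of the manifold of unit normals of $M$. It is a complete covering of $M$ of degree $1$ or $2$, on which $\nu$ is globally defined. The bounded field $Z$ has a complete flow on $\tilde M$. Along a trajectory, \eqref{basic} gives
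$$(|X|^2)'=2|Z|^2,\qquad p'=\langle BZ,Z\rangle,\qquad(|X\pm\nu|^2)'=2\langle Z\pm BZ,Z\rangle\geqslant0 .$$
Since $X$ is bounded, $|Z|^2$ is integrable in time. Hence $|X|^2$ and $p$ converge at $+\infty$, and $|Z|^2=|X|^2-p^2$ tends to $0$. Let $p_\infty\in[-R,R]$ be the limit of $p$. The functions $|X\pm\nu|$ are nondecreasing with limits $|p_\infty\pm1|$.

As $R<3$, we have $p_\infty>1$ if and only if $|X+\nu|>2$ at some time. So $U_+=\{p_\infty>1\}$ is open in $\tilde M$. In the same way $U_-=\{p_\infty<-1\}$ is open. If $|p_\infty|\leqslant1$, then
$$(|Z|^2)'=2\langle Z-pBZ,Z\rangle\geqslant0$$
for large times. Since $|Z|\to0$, the trajectory is a zero of $Z$. This zero is isolated, because ${\rm Id}-pB$ is invertible there.

Thus $U_+\cup U_-$ is the complement of a closed discrete set, and it is connected since $n\geqslant2$. So exactly one of $U_+$, $U_-$ is empty. The involution $\nu\mapsto-\nu$ would exchange them, hence $\tilde M=M$. We choose $\nu$ so that $U_+$ is dense.

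On $U_+$ we have $1-p\leqslant|X-\nu|\leqslant p_\infty-1\leqslant R-1$. By continuity, the map $Y=X+\nu$ satisfies $\langle Y,\nu\rangle\geqslant3-R$ on $M$. For a tangent vector $v$, the vector $dY(v)=v+Bv$ is orthogonal to $\nu$. Therefore $\Phi=Y/|Y|$ satisfies
$$|d\Phi(v)|\geqslant\frac{\langle Y,\nu\rangle}{|Y|^2}\,|v+Bv|\geqslant\frac{(3-R)(1-k)}{16}\,|v| .$$
Since $M$ is complete, $\Phi:M\to\S^n$ is a covering, hence a diffeomorphism.\qed

\section{Estimates on almost extremal surfaces}\label{secest}

In Sections \ref{secest} to \ref{seclower} we fix $g\geqslant1$ and a large number $L$, and we set
$$N=g+1,\qquad\ell=\frac N4+L,\qquad\delta=e^{-\ell},\qquad\varepsilon=N\delta^2,\qquad r=\delta^{1/4}.$$
We assume that an embedded surface $M$ of genus $g$ satisfies $(\Lambda_\varepsilon)$. We will reach a contradiction when $L$ exceeds a universal constant, which proves \eqref{lower}. The constants $C$ do not depend on $L$. Since $N\leqslant4\ell$ and $\ell\geqslant L$, any quantity bounded by $C\ell^C\delta^a$ with $a>0$ is as small as we wish, uniformly in $g$.

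We normalize $M$ by $\lambda_1=2$ and $\int_MX=0$, and write $A=\Vol M$. Then $W\leqslant(1+\varepsilon)A$, and so $2\pi\leqslant A\leqslant4\pi N$ by \eqref{yy}. We set $u=(|X|^2-1)/2$ and consider the measures on $\R^3$ carried by $M$,
$$\mu=\bigl(u^2+|Z|^2+(H-p)^2+(\Delta u)^2\bigr)dv,\qquad\kappa=(1+|B|^2)\,dv .$$
The $L^2$ estimates of the first lemma are of the same kind as those of \cite{AGR,AG2}.

\begin{lemma}\label{l2}
We have $\bigl||X|-1\bigr|\leqslant\delta^{1/3}$ on $M$, $\mu(\R^3)\leqslant C\varepsilon A$ and $\kappa(\R^3)\leqslant CN$.
\end{lemma}

\begin{proof}
The Poincar\'e inequality gives $\int|X|^2\leqslant A$. Since $\int Hp=A$,
$$\int_M\bigl(|Z|^2+(H-p)^2\bigr)+\Bigl(A-\int_M|X|^2\Bigr)=W-A\leqslant\varepsilon A .$$
So $|\int u|\leqslant\varepsilon A/2$. As $\nabla u=Z$, the Poincar\'e inequality gives $\int u^2\leqslant\varepsilon A$.

Let $s=\delta^{1/3}/2$ and suppose that $\bigl||x|-1\bigr|>2s$ for some $x\in M$. On $M\cap B(x,s)$ we have $2|u|\geqslant s(1+|X|)$, and $H^2\leqslant2(H-p)^2+2|X|^2$. Then \eqref{s2} gives $1\leqslant C\varepsilon As^{-4}\leqslant C\ell^2\delta^{2/3}$, which is false. The bound on $\mu$ now follows from
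$$\Delta u=2p(H-p)+4u-2|Z|^2,$$
and the bound on $\kappa$ from \eqref{yy}.
\end{proof}

The next estimate is responsible for the factor $g+1$ in \eqref{lower}.

\begin{lemma}\label{flux}
For $x\in M$ and $0<s\leqslant\delta^{1/2}$,
$$\int_{M\cap B(x,s)}|Z|^2\leqslant Cs\Bigl(\frac{A\,\mu(B(x,r))}N\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\chi$ be equal to $1$ on $B(x,\delta^{1/2})$, to $0$ outside $B(x,r)$, and affine in $\log|X-x|$ in between. By \eqref{s1} on dyadic annuli, $\int(\chi^2+|\nabla\chi|^2)\leqslant CA/\ell\leqslant CA/N$. On $M\cap B(x,s)$ we have $|u-u(x)|\leqslant2s$. Let $\psi$ be the truncation of $u-u(x)$ at the levels $\pm2s$. Then
$$\int_{M\cap B(x,s)}|Z|^2\leqslant\int_M\chi\langle\nabla\psi,\nabla u\rangle=\int_M\psi\bigl(\chi\Delta u-\langle\nabla\chi,Z\rangle\bigr),$$
and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

We partition $\R^3$ into cubes $Q$ of side $r$, and denote by $Q^*$ the concentric cube of side $10r$. We set
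$$\tau=\frac{A\delta}{\sqrt N},\qquad F_Q=\tau+\Bigl(\frac{A\,\mu(Q^*)}N\Bigr)^{1/2},$$
and let $F$ be the function equal to $F_Q$ on $Q$. By Lemma \ref{l2},
\begin{equation}\label{total}
\frac{A\,\mu(\R^3)}N\leqslant CN\tau^2 .
\end{equation}

\begin{lemma}\label{steep}
For every cube $Q$ and every $\theta\in(0,2]$,
$$\Vol\bigl(\{|Z|\geqslant\theta\}\cap Q\bigr)\leqslant C\theta^{-6}\kappa(Q^*)F_Q^2 .$$
Consequently $\int_{M\cap Q}|Z|^7\leqslant C\kappa(Q^*)F_Q^2$.
\end{lemma}

\begin{proof}
We may assume that $Q$ meets $M$. Then $k=\kappa(Q^*)\geqslant r^2/C$ by \eqref{s2}. For $i\geqslant0$, let
$$U_i=\bigl\{|Z|\geqslant(1+2^{-i})\theta/2,\ \ {\rm dist}(X,Q)\leqslant(1-2^{-i})r\bigr\},\qquad a_i=\Vol U_i .$$
These sets increase with $i$, and $a_i\leqslant4\varepsilon A/\theta^2$. We may assume $a_0>0$. Fix $i$ and set $s=2^{-i}\theta(a_{i+1}/k)^{1/2}$. Then $s\leqslant C2^{-i}\ell\,\delta^{3/4}$, so $2s\leqslant\min(\delta^{1/2},2^{-i-1}r)$.

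Cover $U_i$ by balls $B(x,s)$, $x\in U_i$, whose doubles have bounded overlap. For one of them, set $a'=\Vol(U_{i+1}\cap B(x,2s))$ and $k'=\kappa(B(x,2s))$. Lemma \ref{flux} gives $a'\leqslant C\theta^{-2}sF_Q$. Multiplying a cut-off function of $|Z|$ by a cut-off function of $|X-x|$, we obtain $f$ with values in $[0,1]$, equal to $1$ on $U_i\cap B(x,s)$ and to $0$ outside $U_{i+1}\cap B(x,2s)$. By \eqref{basic}, it can be chosen with
$$|\nabla f|+|H|\leqslant C2^i\theta^{-1}(1+|B|)+Cs^{-1}.$$
Hence \eqref{ms} gives
$$\Vol(U_i\cap B(x,s))\leqslant C\Bigl(\frac{4^ia'k'}{\theta^2}+\frac{a'^2}{s^2}\Bigr)\leqslant CF_Q\Bigl(\frac{4^isk'}{\theta^4}+\frac{a'}{\theta^2s}\Bigr).$$
Summing over the balls and using the value of $s$, we get $a_i\leqslant C2^i\theta^{-3}F_Q(ka_{i+1})^{1/2}$. So the bounded sequence $b_i=\theta^6a_i/(kF_Q^2)$ satisfies $b_i\leqslant C2^i\sqrt{b_{i+1}}$, and $b_0\leqslant\prod_i(C2^i)^{2^{-i}}\leqslant C$. The last assertion follows by integration in $\theta$, since $|Z|\leqslant2$.
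\end{proof}

\section{Decomposition into sheets}\label{secsheets}

We first choose a point from which the apparent contour of $M$ is short, by a classical averaging argument.

\begin{lemma}\label{contour}
There is $o\in B(0,\frac14)$ such that $\Gamma=\{\langle X-o,\nu\rangle=0\}$ is a regular level set in $M$ and
$$\int_\Gamma\frac1F\leqslant CN .$$
In particular $\len\Gamma\leqslant C\ell^2\delta$.
\end{lemma}

\begin{proof}
Let $G(x,o)=\langle x-o,\nu(x)\rangle$ on $M\times B(0,\frac14)$. We have $|\nabla_oG|=1$ and $|\nabla_xG|\leqslant3|B|$. So $\{G=0\}$ is a smooth hypersurface, and by Sard's theorem $\Gamma_o=\{G(\cdot,o)=0\}$ is a regular level set for almost every $o$. On $\Gamma_o$ we have $|p|\leqslant\frac14$, hence $|Z|\geqslant\frac12$. We apply the coarea formula to the two projections of $\{G=0\}$, and then the Cauchy--Schwarz inequality and Lemma \ref{steep} in each cube:
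$$\int_{B(0,\frac14)}\int_{\Gamma_o}\frac1F\,do\leqslant C\int_{\{|Z|\geqslant\frac12\}}\frac{|B|}F\leqslant C\sum_Q\kappa(Q^*)\leqslant CN .$$
This gives $o$. The bound on the length follows from $F\leqslant C\sqrt N\tau$, which is a consequence of \eqref{total}.
\end{proof}

For $x\neq o$, let $\Pi(x)$ be the point where the half-line from $o$ through $x$ meets $\S^2$. We regard $\Pi$ as a map from $M$ to $\S^2$. Its signed Jacobian $J$ has the sign of $\langle X-o,\nu\rangle$. Both $J$ and the operator norm $|d\Pi|$ are uniformly Lipschitz functions of $(X,\nu)$, and $|J|=|d\Pi|=1$ when $X=\pm\nu$. Hence
\begin{equation}\label{jac}
\bigl||J|-1\bigr|+\bigl||d\Pi|-1\bigr|\leqslant C(|Z|+|u|),\qquad|\Pi(X)-X|\leqslant C\delta^{1/3}.
\end{equation}

The image of each component $\gamma$ of $\Gamma$ lies in the interior of a closed disc of radius $C\,\len\gamma$. Whenever two discs meet, we replace them by a disc that contains both and whose radius is the sum of their radii. We end with finitely many disjoint closed discs $D_j$, with centres $y_j$ and radii $r_j$, whose interiors cover $\Pi(\Gamma)$ and which satisfy
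\begin{equation}\label{radii}
r_j\leqslant C\,\len(\Gamma\cap\Pi^{-1}D_j).
\end{equation}
By Lemma \ref{l2}, $\Pi^{-1}D_j$ is covered by $C\delta^{1/3}/r_j$ balls of radius $r_j$. So \eqref{s1} gives
\begin{equation}\label{small}
\sum_j\Vol(\Pi^{-1}D_j)\leqslant\delta .
\end{equation}

Let $\Omega$ be the complement in $\S^2$ of the interiors of the $D_j$. It is connected, and $\Pi$ is a finite covering over $\Omega$. Let $m$ be its degree. Since $M$ is embedded, the points of a fibre are at distinct distances from $o$, and ordering them trivializes the covering. So $\Pi^{-1}\Omega$ is a disjoint union of $m$ \emph{sheets} $S_1,\dots,S_m$, each mapped diffeomorphically onto $\Omega$.

By \eqref{jac}, \eqref{small} and Lemma \ref{l2}, we have $|A-4\pi m|\leqslant C\ell^C\delta$. Since $(1+\varepsilon)A\geqslant W\geqslant2\pi^2$, we get
\begin{equation}\label{mult}
m\geqslant2,\qquad A\leqslant5\pi m .
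\end{equation}

Each component $K$ of a set $\Pi^{-1}D_j$ is a compact surface bounded by $e_K\geqslant1$ lifts of $\partial D_j$. We call it a \emph{cap} if $e_K=1$ and a \emph{junction} otherwise. Let $n_i$ be the number of junctions adjacent to $S_i$. We number the sheets so that $n_1\leqslant\dots\leqslant n_m$.

\begin{lemma}\label{count}
We have $n_2\leqslant N+1$ if $m\leqslant3$, and $n_2\leqslant2+\frac23N$ if $m\geqslant4$.
\end{lemma}

\begin{proof}
A connected surface with $e$ boundary circles has Euler characteristic at most $2-e$. Summing over the sheets, the caps and the junctions, we get $2-2g\leqslant2m+2\sum_K(1-e_K)$. Hence
$$\sum_in_i=\sum_{e_K\geqslant2}e_K\leqslant2\sum_K(e_K-1)\leqslant2(g+m-1).$$
If $m=2$, then $n_1=n_2\leqslant g+1$. In general $n_2\leqslant2+2g/(m-1)$.
\end{proof}

\section{Proof of Inequality \eqref{lower}}\label{seclower}

Let $P_i$ be the union of $S_i$ and of the caps adjacent to it. The domains $P_1$ and $P_2$ are disjoint. We will construct on each of them a function that vanishes on the boundary and has Rayleigh quotient less than $2$. This contradicts $\lambda_1=2$.

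Fix $i\in\{1,2\}$ and write $P=P_i$. Let $I$ be the set of the $n_i$ indices $j$ such that $S_i$ is adjacent to a junction over $D_j$. Then $\partial P$ lies over $\bigcup_{j\in I}\partial D_j$. We orient $M$ so that $J>0$ on $S_i$. Each cap in $P$ is mapped onto its disc with degree one. So, for every bounded Borel function $h$ on $\S^2$,
\begin{equation}\label{degree}
\int_P(h\circ\Pi)\,J=\int_{\S^2\setminus\bigcup_{j\in I}D_j}h .
\end{equation}
Let $P^-=P\cap\{J<0\}$ and $w=|Z|+|u|+\mathbf 1_{P^-}$. By \eqref{jac}, on $P$,
\begin{equation}\label{w}
|J-1|\leqslant Cw,\qquad|d\Pi|^2\leqslant1+Cw .
\end{equation}
For $y\in\S^2$ we set $B_y=B(y,20r)$ and
$$F_y=\tau+\Bigl(\frac{A\,\mu(B_y)}N\Bigr)^{1/2},\qquad d(y)=F_y\Bigl(1+\kappa(B_y)+\int_{\Gamma\cap B_y}\frac1F\Bigr).$$

\begin{lemma}\label{w7}
We have $r_j\leqslant Cd(y_j)$ for all $j$, and
$$\int_Pw^7\leqslant C\ell^C\delta^2,\qquad\int_{P\cap\Pi^{-1}D(y,r)}w^7\leqslant Cd(y)^2\quad\text{for all }y\in\S^2 .$$
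\end{lemma}

\begin{proof}
The set $P^-$ lies in the caps and is bounded by components of $\Gamma$. By \eqref{small} and Lemma \ref{l2}, $\int_{P^-}H^2\leqslant C\delta$. So the isoperimetric form of \eqref{ms} gives
$$\Vol(P^-\cap\Pi^{-1}D_j)\leqslant C\,\len(\Gamma\cap\Pi^{-1}D_j)^2 .$$
With Lemmas \ref{l2} and \ref{contour}, this proves the bound on $\int_Pw^7$.

The ball $B(y,3r)$ contains $\Pi^{-1}D(y,r)$, and also $\Pi^{-1}D_j$ whenever $D_j$ meets $D(y,r)$. A cube $Q$ that meets this ball satisfies $Q^*\subset B_y$, hence $F_Q\leqslant F_y$. It follows that $\len(\Gamma\cap B(y,3r))\leqslant d(y)$. This bounds $r_j$, by \eqref{radii}, and the contribution of $P^-$ to the last integral. The contribution of $|Z|$ is bounded by Lemma \ref{steep}. Finally $\int_M|u|^7\leqslant C\delta^{5/3}\varepsilon A\leqslant\tau^2$.
\end{proof}

For $0<d<R\leqslant1$, let $\chi_{y,d,R}$ be the function on $\S^2$ equal to $0$ on $D(y,d)$, to $1$ outside $D(y,R)$, and affine in the logarithm of the distance to $y$ in between.

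\begin{lemma}\label{cutoff}
Let $T=\log(R/d)$. If $d\geqslant d(y)$ or $d\geqslant\delta^{9/10}$, then
$$\int_P|\nabla(\chi_{y,d,R}\circ\Pi)|^2\leqslant\frac{2\pi}T+\frac C{T^2},\qquad\int_{\S^2}(1-\chi_{y,d,R})\leqslant\frac{CR^2}T .$$
\end{lemma}

\begin{proof}
The second inequality is a direct computation. For the first, let $P(s)=P\cap\Pi^{-1}D(y,s)$. Lemma \ref{w7} gives $\int_{P(s)}w^7\leqslant Cds$ for all $s\geqslant d$. Indeed, its local bound applies if $d\geqslant d(y)$ and $s\leqslant r$. In the other cases $ds\geqslant\min(\tau r,\delta^{9/5})$, and its global bound applies.

By \eqref{degree}, \eqref{w} and the H\"older inequality,
$$\Vol P(s)\leqslant\pi s^2+C(ds)^{1/7}(\Vol P(s))^{6/7}.$$
So $\Vol P(s)\leqslant Cs^2$ and $\int_{P(s)}w\leqslant Cs^2(d/s)^{1/7}$. Let $h$ be equal to ${\rm dist}(y,\cdot)^{-2}$ on $D(y,R)\setminus D(y,d)$ and to $0$ elsewhere. Summing over dyadic annuli, we get $\int_P(h\circ\Pi)\,w\leqslant C$. Using \eqref{degree} and \eqref{w} again,
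$$T^2\int_P|\nabla(\chi_{y,d,R}\circ\Pi)|^2\leqslant\int_P(h\circ\Pi)(J+Cw)\leqslant\int_{\S^2}h+C\leqslant2\pi T+C .$$
\end{proof}

We now build the test function. Call $j\in I$ \emph{isolated} if $y_j$ is at distance more than $50r$ from $y_{j'}$ for every other $j'\in I$.

For an isolated $j$, set $d_j=\max(r_j,d(y_j))=\tau z_j$ and $\chi_j=\chi_{y_j,d_j,N^{-1/2}}$. The corresponding balls $B_{y_j}$ are disjoint, and
$$0\leqslant\log z_j\leqslant C+\frac{A\,\mu(B_{y_j})}{N\tau^2}+\kappa(B_{y_j})+\int_{\Gamma\cap B_{y_j}}\frac1F .$$
So \eqref{total} and Lemmas \ref{l2}, \ref{contour} and \ref{count} give $\sum_j\log z_j\leqslant CN$. The same bounds give $z_j\leqslant CN^{3/2}$. For $\chi_j$ we have $T=\ell-\log(Az_j)\geqslant\ell/2$, hence
\begin{equation}\label{iso}
\int_P|\nabla(\chi_j\circ\Pi)|^2\leqslant\frac{2\pi}\ell+\frac{C\log(Az_j)}{\ell^2}.
\end{equation}

Let $Y$ be the set of the remaining centres $y_j$, $j\in I$. There is $Y'\subset Y$ with $\#Y'\leqslant\frac12\#Y$ such that each point of $Y$ is within distance $50r$ of $Y'$. To see this, take a maximal subset of $Y$ with mutual distances greater than $50r$; both it and its complement in $Y$ have the covering property. We set
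$$\chi'=\min_{y\in Y}\chi_{y,\delta^{9/10},r},\qquad\chi''=\min_{y\in Y'}\chi_{y,60r,N^{-1/2}},\qquad\chi_*=\frac{\chi'+\chi''}2,$$
with $\chi_*=1$ if $Y$ is empty. The function $\chi_*$ vanishes on $D_j$ when $y_j\in Y$, and $\chi''=0$ wherever $\chi'<1$. The two values of $T$ are $\frac{13}{20}\ell$ and $\frac14\ell-O(\log\ell)$. The Dirichlet integral of a minimum is at most the sum of the Dirichlet integrals. So, for large $L$,
\begin{equation}\label{clus}
\int_P|\nabla(\chi_*\circ\Pi)|^2\leqslant\frac{2\pi\,\#Y}{4\ell}\Bigl(\frac{20}{13}+2+\frac{C\log\ell}\ell\Bigr)\leqslant\frac{2\pi\,\#Y}\ell .
\end{equation}

Let $\chi$ be the minimum of $\chi_*$ and of the $\chi_j$, and let $f=\chi\circ\Pi$ on $P$. Then $\chi$ vanishes on $\bigcup_{j\in I}D_j$, so $f$ vanishes on $\partial P$. By \eqref{iso}, \eqref{clus} and $N\leqslant4\ell$,
$$\int_P|\nabla f|^2\leqslant\frac{2\pi n_i+C\log A}\ell .$$
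By \eqref{degree}, \eqref{w} and Lemmas \ref{w7} and \ref{cutoff},
$$\int_Pf^2\geqslant\int_{\S^2}\chi^2-C\int_Pw\geqslant4\pi-\frac C\ell .$$
So the Rayleigh quotient of $f$ is at most $(n_i+C\log A)/2\ell$.

If $m\leqslant3$, then $A\leqslant15\pi$ and $n_i\leqslant N+1$, by \eqref{mult} and Lemma \ref{count}. If $m\geqslant4$, then $A\leqslant4\pi N$ and $n_i\leqslant2+\frac23N$. In both cases the Rayleigh quotient is at most
$$\frac{N+C}{2\ell}=2\,\frac{N+C}{N+4L},$$
which is less than $2$ as soon as $4L>C$. This is the required contradiction, and \eqref{lower} follows.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
The function $(g+1)e^{-g/2}$ is decreasing for $g\geqslant1$, so $M$ has genus $0$ by \eqref{lower}. We rescale so that $\Vol M=4\pi$. By \eqref{yy} we have $\lambda_1\leqslant2$, hence $4\pi\leqslant W\leqslant4\pi(1+\varepsilon)$. By the Gauss--Bonnet formula, the trace-free part $B^\circ$ of $B$ satisfies $\int|B^\circ|^2\leqslant C\varepsilon$. When this integral is small, De Lellis and M\"uller \cite{DM1,DM2} provide a conformal diffeomorphism $\S^2\to M$ whose conformal factor differs from $1$ by at most $C(\int|B^\circ|^2)^{1/2}$ at every point. Since $1\leqslant\|H\|_2^2\leqslant1+\varepsilon$, this gives the bi-Lipschitz estimate. The estimate on the eigenvalues follows from the min-max principle.
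\end{proof}

\section{Some examples}\label{secex}

\subsection{Proof of Inequality \eqref{upper}}
It is enough to treat large $N=g+1$. Let $\rho$, $y_j$ and $V_j$ be as in Section \ref{part}. For a universal constant $L$ to be chosen, we now set
$$\ell=\frac N4-L,\qquad\tau=\rho e^{-\ell},\qquad E=N^2\tau^2=c_0^2e^{2L}Ne^{-N/2}.$$
The constants below do not depend on $L$, provided that $N$ is large in terms of $L$. We will construct an embedded surface of genus $N-1$ with $\|H\|_2^2\leqslant1+CE$ and $\lambda_1\geqslant2-CE$.

Let $\eta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. For $s\geqslant\tau$ we define $v$ by
$$v(\tau)=0,\qquad v'(s)=\frac{\eta(s/\rho)\sin\tau}{\sqrt{\sin^2s-\sin^2\tau}}\ \text{ on }(\tau,3\rho],\qquad v(s)=h:=v(3\rho)\ \text{ for }s\geqslant3\rho .$$
Let $s(\omega)$ be the distance from $\omega\in\S^2$ to $\{y_1,\dots,y_N\}$, and
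$$\Sigma=\{(\omega,t)\in\S^2\times\R\ :\ s(\omega)\geqslant\tau,\ t=\pm v(s(\omega))\},\qquad\Sigma_+=\Sigma\cap\{t\geqslant0\}.$$
Near $t=0$ the profile $s(t)$ is an even solution of $s''=\sin s\cos s/\sin^2\tau$. So $\Sigma$ is a smooth, connected, embedded surface of genus $N-1$. For $s\leqslant2\rho$ the quantity $v'\sin s/\sqrt{1+v'^2}$ is constant, which means that the mean curvature $H_\Sigma$ of $\Sigma$ in $\S^2\times\R$ vanishes. It also vanishes for $s\geqslant3\rho$, and it is $O(\tau/\rho^2)$ in between. For $s\leqslant3\rho$ we have $|\nabla t|\leqslant\sin\tau/\sin s$ and $h-v(s)\leqslant C\tau\log(4\rho/s)$. Integration gives
\begin{equation}\label{sigma}
|t|+|H_\Sigma|\leqslant C\sqrt E,\qquad\int_\Sigma|\nabla t|^2\leqslant CE,\qquad\int_{\Sigma_+}(h-t)^2\leqslant C\tau^2 ,
\end{equation}
and shows that the part of $\Sigma_+$ over $V_j$ has area $\frac{4\pi}N(1+O(E))$.

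Let $M\subset\R^3$ be the image of $\Sigma$ by the conformal map $(\omega,t)\mapsto e^t\omega$. Its mean curvature is $H=e^{-t}(H_\Sigma+\nu_t)$, where $\nu_t$ is the vertical component of the unit normal $\nu$ of $\Sigma$. We have $2\int_\Sigma H_\Sigma\nu_t=\int_\Sigma\Delta t=0$, and $\Vol M=\int_\Sigma\cosh2t\geqslant\Vol\Sigma$. Hence
\begin{equation}\label{hm}
\|H\|_2^2\leqslant1+CE,\qquad\|H\|_\infty\leqslant1+C\sqrt E .
\end{equation}

For $f\in H^1(\Sigma_+)$ we write $e(f)=\int_{\Sigma_+}|\nabla f|^2$ and $\|f\|^2=\int_{\Sigma_+}f^2$.

\begin{lemma}\label{evenodd}
The following holds if $L$, and then $N$, are large enough.
\begin{enumerate}
\item If $\int_{\Sigma_+}f=0$, then $e(f)\geqslant(2-CE)\|f\|^2$.
\item If $f=0$ on $\partial\Sigma_+$, there is a constant $\bar f$ such that
$$\|f-\bar f\|^2+\frac1N\|f\|^2\leqslant Cq(f),\qquad\text{where }q(f)=e(f)-2\|f\|^2 .$$
\end{enumerate}
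\end{lemma}

\begin{proof}
We call \emph{neck} the part of $\Sigma_+$ over a disc $D(y_j,\rho)$. Outside the necks, the projection to $\S^2$ distorts the metric by a factor $1+O(E)$. On a neck, the polar angle $\theta$ and
$$\sigma=\int_s^\rho\frac{dx}{\sqrt{\sin^2x-\sin^2\tau}}=\log\frac\rho s+O(1)$$
are conformal coordinates, with $0\leqslant\sigma\leqslant T=\ell+O(1)$. The area element is at most $C\rho^2e^{-2\sigma}d\sigma\,d\theta$. Let $\varphi$ be a function on a neck, with zero mean on $\{\sigma=0\}$ and Dirichlet integral $e_\varphi$. Expansion in Fourier series shows two things. First, $\int\varphi(\sigma,\theta)^2d\theta\leqslant C(1+\sigma)e_\varphi$, so that the integral of $\varphi^2$ over the neck is at most $Ce_\varphi/N$. Second, the harmonic extension of $\varphi|_{\sigma=0}$ to $D(y_j,\rho)$ has Dirichlet integral at most $e_\varphi\coth T$.

Given $f$, let $b_j$ be its mean over $\partial D(y_j,\rho)$. Let $b$ be the function equal to $b_j$ on $V_j$, and $a=\int_{\S^2}b^2$. We also view $b$ as a function on $\Sigma_+$, and then $\|b\|^2=(1+O(E))a$. Let $\tilde f$ be the function on $\S^2$ that agrees with $f$ outside the discs $D(y_j,\rho)$ and is harmonic inside, and let $\tilde e$ be its Dirichlet integral. The Poincar\'e and trace inequalities on the discs $D(y_j,C_0\rho)$ give
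\begin{equation}\label{step}
\int_{\S^2}(\tilde f-b)^2\leqslant\frac{C\tilde e}N .
\end{equation}

(1) Taking $\varphi=f-b_j$ on each neck, we get $\tilde e\leqslant(1+o(1))e(f)$ and $\|f-b\|^2\leqslant Ce(f)/N$. If $\tilde f$ is orthogonal to the affine functions, then $\int\tilde f^2\leqslant\tilde e/6$, and so $\|f\|^2\leqslant e(f)/4$. Hence the Neumann problem on $\Sigma_+$ has at most four eigenvalues less than $4$, one of which is $0$.

For a unit vector $\xi\in\R^3$, the function $\phi=\langle\omega,\xi\rangle$ satisfies the Neumann condition, $\|\phi\|\geqslant1$, and
$$(\Delta-2)\phi=2H_\Sigma\langle\nu,(\xi,0)\rangle-|\nabla t|^2\phi,\qquad|\langle\nu,(\xi,0)\rangle|\leqslant|\nabla t| .$$
By \eqref{sigma}, both $\int|(\Delta-2)\phi|$ and $\|(\Delta-2)\phi\|^2$ are at most $CE$. So, if $\beta$ is a large enough universal multiple of $E$,
$$\int_{\Sigma_+}(\Delta-2+\beta)\phi\,(\Delta-4)\phi=\|(\Delta-2)\phi\|^2+(\beta-2)\int_{\Sigma_+}\phi\,(\Delta-2)\phi-2\beta\|\phi\|^2<0 .$$
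As in Temple's inequality, it follows that $(2-\beta,4)$ contains at least three eigenvalues. So no eigenvalue lies in $(0,2-\beta]$.

(2) On the $j$-th neck we now take $\varphi=f-b_j(1-\sigma/T)$. It is orthogonal to $1-\sigma/T$ for the Dirichlet integral. Hence
$$e(f)=e'+\frac{2\pi}T\sum_jb_j^2=e'+\frac N{2T}\,a,$$
where $e'$ is the sum of the $e_\varphi$ and of the Dirichlet integral of $f$ outside the necks. We have $\tilde e\leqslant2e'$ and, by \eqref{step},
$$\|f-b\|^2\leqslant C\Bigl(\frac{e'}N+\frac a{N^2}\Bigr).$$
Expanding $(\|b\|+\|f-b\|)^2$, we get $\|f\|^2\leqslant(1+C/N)a+e'/4$. On the other hand, $N/2T\geqslant2+8(L-C)/N$. So we can fix $L$ such that $q(f)\geqslant e'/2+a/N$, which bounds $\|f\|^2/N$. Let $\bar f$ be the mean of $\tilde f$ on $\S^2$. The Poincar\'e inequality on $\S^2$ and \eqref{step} give $\|b-\bar f\|^2\leqslant Ce'$, and the claim follows.
\end{proof}

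Let $f\in H^1(\Sigma)$ satisfy $\int_\Sigma f=0$. Let $f_0$ and $f_1$ be the restrictions to $\Sigma_+$ of its even and odd parts in $t$. The Dirichlet integral is conformally invariant, so
$$\int_M|\nabla f|^2=2e(f_0)+2e(f_1),\qquad\int_Mf^2=2\int_{\Sigma_+}(f_0^2+f_1^2)\cosh2t+4\int_{\Sigma_+}f_0f_1\sinh2t .$$
Since $\int_{\Sigma_+}f_0=0$, the last integral is equal to
$$\int_{\Sigma_+}f_0(f_1-\bar f_1)\sinh2t+\bar f_1\int_{\Sigma_+}f_0(\sinh2t-\sinh2h).$$
Lemma \ref{evenodd} gives $\bar f_1^{\,2}\leqslant CNq(f_1)$. By \eqref{sigma}, the expression above is therefore at most $C\sqrt E\,\|f_0\|\,q(f_1)^{1/2}$. As $NE$ is small, we obtain
$$\int_Mf^2\leqslant(2+CE)\|f_0\|^2+2\|f_1\|^2+q(f_1)\leqslant(1+CE)\bigl(e(f_0)+e(f_1)\bigr).$$
This holds on a hyperplane of $H^1(M)$, so $\lambda_1(M)\geqslant2-CE$. With \eqref{hm}, this proves \eqref{upper} and completes the proof of Theorem \ref{main}.\qed

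\subsection{Proof of Theorem \ref{immersed}}
Let $N=g+2$ be large, and let the $y_j$ be as in Section \ref{part}. We assign to each $y_j$ an element $\pm1$ of $\mathbb Z/3\mathbb Z$, in such a way that the sum is zero. Let $\Phi:\Sigma\to\S^2$ be the cyclic branched covering of degree $3$ with these monodromies. By the Riemann--Hurwitz formula, $\Sigma$ has genus $N-2=g$.

We claim that $\lambda_1=2$ for the singular metric pulled back by $\Phi$. The functions invariant under the deck group give the spectrum of $\S^2$. Let $f$ be a complex function that transforms by a nontrivial character. It has zero mean on the lift of every circle $\partial D(y_j,s)$ with $s\leqslant\rho$. So $\int|f|^2\leqslant C\rho^2\int|\nabla f|^2$ over $\Phi^{-1}D(y_j,\rho)$. The function $|f|$ descends to $\S^2$. Applying the Poincar\'e inequality to it on the discs $D(y_j,C_0\rho)$ and summing, we get $\int_\Sigma|f|^2\leqslant\frac CN\int_\Sigma|\nabla f|^2$. This proves the claim for large $N$.

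We now remove the branch points with Enneper's surface. Near each of them we can write $\Phi(z)=\Psi(z^3,0)$, where $z$ is a complex coordinate with $|z|<3z_0$ and $\Psi$ is a M\"obius transformation sending the plane $\mathbb C\times\{0\}$ into $\S^2$. For $t>0$, the map
$$z\mapsto\bigl(z^3-3t^2\bar z,\ 3t\,{\rm Re}\,z^2\bigr)$$
is a conformal minimal immersion, with metric $9(|z|^2+t^2)^2|dz|^2$. We cut off the terms containing $t$ on $\{z_0\leqslant|z|\leqslant2z_0\}$ and compose with $\Psi$. For small $t$, this gives immersions $X_t:\Sigma\to\R^3$ that converge smoothly to $\Phi$ as $t\to0$.

On $\{|z|\leqslant z_0\}$, $X_t$ is the image of a minimal surface by the fixed conformal map $\Psi$, so its mean curvature is bounded uniformly in $t$. By dominated convergence, $\|H\|_2\to1$. Moreover the conformal structures and the area forms of the $X_t$ converge uniformly to those of $\Phi$. Normalized first eigenfunctions are therefore bounded in $H^1(\Sigma)$ for a fixed smooth metric. A weak limit has mean $0$ and norm $1$ for the singular metric, hence $\liminf\lambda_1(X_t)\geqslant2$. So $X_t$ satisfies $(\Lambda_\varepsilon)$ when $t$ is small.\qed

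\end{document}
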